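\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\al}{\alpha}
\newcommand{\del}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\sig}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\db}{\bar{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title[Sublinear entropy growth and smooth models]
{A $\Z^2$ action with sublinear entropy growth need not have a smooth model}
\author{Claude}
\date{Autonomous unpublished manuscript}

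\begin{abstract}
An ergodic transformation of finite entropy is always isomorphic to a
diffeomorphism of a compact manifold with an invariant Borel measure. For
$\Z^k$ actions, Katok and Thouvenot showed that such a model can exist only if
the entropy of cubes grows at most linearly with their side. We show that for
$k\ge 2$ even sublinear growth is not sufficient: there is a free, weakly
mixing, strictly ergodic subshift with $e^{o(n)}$ patterns of side $n$ which is
not a factor of any $C^{1+\al}$ action, whatever the invariant measure. We
deduce that the existence of a smooth model cannot be decided by slow entropy,
at any scale.
\end{abstract}

\keywords{smooth realization, commuting diffeomorphisms, slow entropy, subshifts}
\subjclass[2020]{37A35, 37A15, 37C85, 37B10}

\maketitle
\tableofcontents

\section*{Introduction}

By a {\em smooth model} of a measure preserving $\Z^k$ action we mean an
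isomorphic action by $C^{1+\al}$ diffeomorphisms, for some $\al>0$, of a compact
manifold with an invariant Borel probability measure. The measure may be singular
and the dimension is arbitrary. For $k=1$ the existence of such a model is
settled by counting orbits: an ergodic transformation has one if and only if its
entropy is finite. We prove that for $k\ge2$ counting orbits does not settle it.
We construct a $\Z^2$ action whose orbit growth is well within the range allowed
for diffeomorphisms, but which has no smooth model. We then exhibit two actions
with the same slow entropy at every scale, of which exactly one has a smooth
model.

The result for $k=1$ combines Kushnirenko's entropy bound with the theorem of
Lind and Thouvenot \cite{LT} that every aperiodic ergodic transformation of
finite entropy is isomorphic to a hyperbolic automorphism of $\T^2$ with a
suitable invariant measure. For $k\ge2$ the basic work is that of Katok and
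Thouvenot \cite{KT}; see also the survey \cite{KKW}. They showed that for an
action by Lipschitz homeomorphisms of a compact space of finite box dimension,
most names on a cube of side $n$ are covered by $e^{O(n)}$ small Hamming balls.
They also built $\Z^2$ actions which violate this bound although they have zero
entropy in every direction. Hochman \cite{Ho} carried the method over to infinite
measures, and pointed out that no criterion for the existence of a model is known
when $k\ge2$. There are further restrictions on the entropies of individual
elements, such as Hu's subadditivity theorem \cite{Hu}, but these say nothing
when all those entropies vanish.

This leaves the following question: are obstructions of entropy type the only
ones? In particular, does a $\Z^k$ action with only $e^{o(n)}$ names on cubes of
side $n$ have a smooth model? We answer it negatively, for a class of models
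wider than the one above.

\begin{defn}\label{d:reg}
A {\em regular system} $(M,\mu,f,g)$ consists of a compact set $M\subset\R^d$,
two commuting homeomorphisms $f,g$ of $M$, and a Borel probability measure $\mu$
invariant under both, with the following property. There are $K\ge1$,
$\al\in(0,1]$ and a Borel map $A$ from $M$ to the $d\times d$ matrices of norm
at most $K$, such that $f$ and $g$ are $K$-Lipschitz and
\begin{equation}\label{taylor}
|f(y)-f(x)-A(x)(y-x)|\le K|y-x|^{1+\al},\qquad x,y\in M.
\end{equation}
\end{defn}

A $C^{1+\al}$ action of $\Z^2$ on a compact manifold, with or without boundary,
is a regular system for each of its invariant measures. Indeed, embed the
manifold in $\R^d$, extend the first generator to a compactly supported
$C^{1+\al}$ map of $\R^d$, and take for $A$ the derivative of the extension.

For a subshift $X\subset\{0,1\}^{\Z^2}$, with shifts $\sig^v$, let $p_X(n)$ be
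the number of $n\times n$ patterns which occur in $X$.

\begin{thm}\label{main}
There is a minimal, uniquely ergodic subshift $X\subset\{0,1\}^{\Z^2}$, with
invariant measure $\nu$, such that
\begin{enumerate}
\item the action $\Xb=(X,\nu,\sig)$ is free and weakly mixing;
\item $\log p_X(n)=o\big(n/(\log n)^{1/7}\big)$;
\item $\Xb$ is not a measure theoretic factor of any regular system. In
particular, $\Xb$ has no smooth model.
\end{enumerate}
\end{thm}

By (2) every $\sig^v$ has zero entropy. Moreover, in its usual metric $X$ has
box dimension zero and the shifts are Lipschitz. So $\Xb$ does have a model of
the kind that the method of \cite{KT} rules out for their examples, and any proof
of (3) must use derivatives.

The closest result in spirit is the recent construction by OpenAI \cite{OA} of a
zero entropy transformation with no $C^\infty$ model preserving a smooth positive
volume. That obstruction depends on the volume, as it must by \cite{LT}. The
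device of replacing a rate of convergence for Lyapunov exponents by a bound which
is summable over dyadic time scales appears in \cite{OA}, and we use it too. Our
summable quantity is different, and in our argument the commuting map does the
work that volume does there.

Here is an outline. An orbit segment of $f$ is usually determined, to very high
precision, by its endpoints and its rough shape (Section \ref{s:pin}). Applying
$g$ to the segment loses precision, but the loss can be repaired from the two new
endpoints. Consequently, at many scales $N$, a typical $N\times N$ name can be
recovered from $O(N)$ bits and a fixed table of subexponential size (Section
\ref{s:desc}). There are few such tables, and a random block construction escapes
all of them (Section \ref{s:X}). Slow entropy is treated in Section \ref{s:slow},
and $\Z^k$ in Section \ref{s:Zk}.

Throughout, $\db$ is the normalized Hamming distance between patterns of the same
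shape, $\log$ is the natural logarithm, and $[a,b)$ is an interval of integers.

\section{Orbit segments are pinned by their endpoints}\label{s:pin}

In this section and the next we fix a regular system, and we put
$\kappa=2d\log(1+K)$.

\begin{defn}
Given $N\ge1$ and $\beta>0$, let $R=(dNe^{\kappa+\beta N})^{1/2}$. A point
$x\in M$ is {\em $(N,\beta)$-good} if
$$
\sum_{t\in\Z}|v_t|^2\le R^2\sum_{t\in\Z}|v_{t+1}-A(f^tx)v_t|^2
$$
for every sequence $(v_t)$ in $\R^d$ which vanishes outside $[0,N)$.
\end{defn}

\begin{lem}\label{good}
There are numbers $\Delta_N\ge0$ such that
\begin{enumerate}
\item $\sum_i\Delta_{N_i}\le\kappa$ whenever $N_{i+1}\ge2N_i$ for all $i$;
\item for all $N$ and $\beta$, the set of points which are not
$(N,\beta)$-good has measure at most $4\kappa\Delta_N/\beta^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $x$. For a finite interval $I$, let $G_I$ be the matrix of the quadratic
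form $\sum_t|v_{t+1}-A(f^tx)v_t|^2$ on the sequences supported in $I$. It is
positive definite and block tridiagonal, and $\|G_I\|\le(1+K)^2$. If
$I'\subset I$, then $G_{I'}$ is a principal submatrix of $G_I$. Put
$J(I)=\log\det G_I$ and $J(\emptyset)=0$.

The Hadamard--Fischer inequality \cite[Section 7.8]{HJ} says that
\begin{equation}\label{HF}
J(I\cup I')+J(I\cap I')\le J(I)+J(I')
\end{equation}
whenever $I\cup I'$ is an interval. In particular, adding one site at either end
of an interval increases $J$ by at most $\kappa$.

Also, adding a site on the left does not decrease $J$. To see this, note that on
sequences supported in $[a-1,b)$ the term $t=a-2$ of the form is $|v_{a-1}|^2$.
So $G_{[a-1,b)}$ is the sum of the identity in its first block and a positive
semidefinite matrix whose lower corner is $G_{[a,b)}$. The Schur complement of
that corner in $G_{[a-1,b)}$ is therefore at least the identity. It follows, in
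particular, that $J\ge0$.

For $0\le t<N$ define
$$
D_t=J[0,t)+J[t,N)-J[0,N)\ge0,\qquad D=\max_tD_t .
$$
By the last two paragraphs $D_{t-1}\ge D_t-\kappa$. Since $D_0=0$, summing
downwards from an index where the maximum is attained gives
\begin{equation}\label{tent}
\sum_{t=0}^{N-1}D_t\ge\sum_{j\ge0}\max(D-j\kappa,0)\ge\frac{D^2}{2\kappa}.
\end{equation}

Write $G=G_{[0,N)}$. Deleting the $t$-th block row and column of $G$ leaves
$G_{[0,t)}\oplus G_{[t+1,N)}$. By Jacobi's formula for complementary minors, the
$t$-th diagonal block of $G^{-1}$ has determinant
$$
\exp\big(J[0,t)+J[t+1,N)-J[0,N)\big)\le e^{D_t}.
$$
The eigenvalues of this block are at least $(1+K)^{-2}$, so each of them is at
most $e^{\kappa+D}$. Hence
$\|G^{-1}\|\le\operatorname{tr}G^{-1}\le dNe^{\kappa+D}$, and $x$ is
$(N,\beta)$-good as soon as $D\le\beta N$.

Now let $x$ vary, and put $a_n=\int J[0,n)\,d\mu$. Then $0\le a_n\le\kappa n$.
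By (\ref{HF}) for the intervals $[0,n)$ and $[1,n+1)$, and the invariance of
$\mu$, the sequence $(a_n)$ is concave. Thus $a_n/n$ is nonincreasing, and
$$
\Delta_N=\frac{a_N}{N}-\frac{a_{2N}}{2N}
$$
satisfies (1). Concavity also makes $a_s+a_t-a_{s+t}$ nondecreasing in each
variable, so
$$
\int D_t\,d\mu=a_t+a_{N-t}-a_N\le2a_N-a_{2N}=2N\Delta_N .
$$
By (\ref{tent}) we get $\int D^2\,d\mu\le4\kappa N^2\Delta_N$, and Markov's
inequality gives (2).
\end{proof}

The next lemma is a finite time form of the uniqueness part of the shadowing
lemma. It assumes no hyperbolicity, because both ends are held fixed.

\begin{lem}\label{pin}
Let $x$ be $(N,\beta)$-good, let $r=(2KR)^{-1/\al}$ and let $\eta>0$. Suppose
that $w_{-1},w_0,\dots,w_N\in M$ satisfy
\begin{itemize}
\item $|w_{s+1}-f(w_s)|\le2K\eta$ for $-1\le s<N$;
\item $|w_s-f^sx|\le r$ for $0\le s<N$;
\item $|w_s-f^sx|\le\eta$ for $s=-1$ and $s=N$.
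\end{itemize}
Then $|w_s-f^sx|\le6KR\sqrt{N+1}\,\eta$ for all $s$.
\end{lem}

\begin{proof}
Put $v_s=w_s-f^sx$ for $0\le s<N$, and $v_s=0$ otherwise. Then
$$
|v_{s+1}-A(f^sx)v_s|\le3K\eta+Kr^{\al}|v_s|,\qquad -1\le s<N .
$$
For $0\le s<N-1$ this follows from (\ref{taylor}). For $s=N-1$ we use also the
bound on $w_N$, and for $s=-1$ we use the bound on $w_{-1}$ and the Lipschitz
constant of $f$. For the remaining $s\in\Z$ the left side vanishes. As $x$ is
good,
$$
\|v\|_2\le3KR\sqrt{N+1}\,\eta+KRr^{\al}\|v\|_2
=3KR\sqrt{N+1}\,\eta+\tfrac12\|v\|_2 .
$$
The assertion follows.
\end{proof}

\section{Names in regular systems have short descriptions}\label{s:desc}

We first define a family of sets of patterns which does not depend on any
dynamical system. Fix integers $\Lambda\ge N\ge1$.

\begin{defn}\label{d:table}
A {\em table} consists of an integer $1\le h\le N$, a set $V=\{1,\dots,|V|\}$
with $|V|\le\Lambda$, two relations $E,E'\subset V\times V$, and a labelling
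$\la:V\to\{0,1\}^{[0,h)}$.

A {\em row} is a sequence $\rho=(\rho_{-1},\dots,\rho_N)$ in $V$ whose
consecutive pairs belong to $E$. Its {\em ends} are $\rho_{-1}$ and $\rho_N$. A
row $\rho'$ {\em follows} $\rho$ if $(\rho_s,\rho'_s)\in E'$ for all $s$.

Let $q=\lceil N/h\rceil$. A sequence of rows $\rho^0,\dots,\rho^{q-1}$
{\em prints} the pattern $u\in\{0,1\}^{[0,N)^2}$ given by
$$
u(s,jh+t)=\la(\rho^j_s)_t,\qquad 0\le t<h .
$$
An index $j\ge1$ is {\em forced} if $\rho^j$ is the lexicographically first of
the rows which follow $\rho^{j-1}$ and have the same ends as $\rho^j$.

For a table and an integer $0\le b\le N$, form the set $L$ of patterns printed
by sequences in which all but at most $b$ of the indices $j\ge1$ are forced. We
denote the family of all these sets $L$ by $\Lcal(N,\Lambda)$.
\end{defn}

Counting the choices of $h$, $b$, $|V|$, $E$, $E'$ and $\la$, we find
\begin{equation}\label{count}
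|\Lcal(N,\Lambda)|\le N(N+1)\,\Lambda\,2^{2\Lambda^2+N\Lambda}\le e^{4\Lambda^2}.
\end{equation}

The following theorem is the obstruction on which Theorem \ref{main} rests.

\begin{thm}\label{desc}
Let $(M,\mu,f,g)$ be a regular system and let $\phi:M\to[0,1]$ be Lipschitz.
There is a constant $C$ with the following property. Let $N\ge C$, and let
$\Lambda$ be an integer such that $\del=(\log\Lambda)/N$ lies in
$[N^{-1/2},1]$. Then there is $L\in\Lcal(N,\Lambda)$ with
$$
\log|L|\le CN\Big(1+\frac{\Delta_N}{\del^3}\Big)
$$
such that, for every $x$ in a set of measure at least $\frac12$, some $u\in L$
satisfies
\begin{equation}\label{approx}
|u(s,t)-\phi(f^sg^tx)|\le\tfrac23\qquad\text{for all }(s,t)\in[0,N)^2 .
\end{equation}
\end{thm}

\begin{proof}
{\bf Part I: the table.}
Let $\beta\in(0,1]$, to be fixed in a moment. With $R$ and $r$ as in Section
\ref{s:pin}, put
$$
h=\lceil\beta N\rceil,\qquad \ep=\frac{r}{3K^h},\qquad
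\eta=\frac{\ep}{6KR\sqrt{N+1}} .
$$
Let $V$ be a maximal $\eta$-separated subset of $M$, numbered in any order.
Comparing volumes gives $|V|\le(1+2\operatorname{diam}(M)/\eta)^d$. Hence, for
$N\ge2$,
$$
\log|V|\le C_0(\beta N+\log N),
$$
where $C_0\ge1$ depends only on the system. We take $\beta=\del/(2C_0)$. Since
$\del N\ge\sqrt N$, we have $|V|\le\Lambda$ for large $N$. Define
\begin{align*}
E&=\{(v,v'):|v'-f(v)|\le2K\eta\},\\
E'&=\{(v,v'):|v'-g^h(v)|\le2K^h\ep\},
\end{align*}
and let $\la(v)_t$ be an element of $\{0,1\}$ nearest to $\phi(g^tv)$. Finally
put
$$
b=\min\big(N,\lfloor8\kappa q\Delta_N/\beta^2\rfloor\big),
$$
and let $L$ be the corresponding member of $\Lcal(N,\Lambda)$.

Each $v\in V$ has at most $(4K+1)^d$ successors under $E$. A sequence of rows is
determined by its set of forced indices, the ends of all its rows, and the
remaining entries of $\rho^0$ and of the rows which are not forced. Therefore
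$$
|L|\le2^q\,\Lambda^{2q}\,(4K+1)^{dN(b+1)} .
$$
As $q\le2/\beta=4C_0/\del$ and $\log\Lambda=\del N$, this is the required bound
on $|L|$.

\medskip

{\bf Part II: printing a name.}
For $x\in M$, call $j\in[1,q)$ {\em bad} if $g^{jh}x$ is not $(N,\beta)$-good.
Since $g$ preserves $\mu$, Lemma \ref{good} bounds the expected number of bad
indices by $4\kappa q\Delta_N/\beta^2$. So there are at most $b$ of them for all
$x$ in a set of measure at least $\frac12$. Fix such an $x$.

Write $p^j_s=f^sg^{jh}x$, and choose $\bar p^j_s\in V$ within $\eta$ of $p^j_s$.
Each sequence $\bar p^j=(\bar p^j_s)_{-1\le s\le N}$ is a row, because $f$ is
$K$-Lipschitz. We define inductively rows $\rho^j$ such that
\begin{equation}\label{track}
|\rho^j_s-p^j_s|\le\ep,\qquad-1\le s\le N .
\end{equation}
If $j=0$ or $j$ is bad, let $\rho^j=\bar p^j$.

Suppose that $j\ge1$ is not bad. Since $f$ and $g$ commute,
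$p^j_s=g^hp^{j-1}_s$. The inductive hypothesis then gives
\begin{equation}\label{push}
|g^h(\rho^{j-1}_s)-p^j_s|\le K^h\ep .
\end{equation}
As $\eta\le K^h\ep$, the row $\bar p^j$ follows $\rho^{j-1}$. Let $\rho^j$ be the
first row which follows $\rho^{j-1}$ and has the same ends as $\bar p^j$. Then
$j$ is forced. By (\ref{push}) and the definition of $E'$,
$$
|\rho^j_s-p^j_s|\le3K^h\ep=r .
$$
Lemma \ref{pin}, applied at the point $g^{jh}x$, improves this to (\ref{track}).

The pattern $u$ printed by $\rho^0,\dots,\rho^{q-1}$ thus belongs to $L$. For
$0\le t<h$, (\ref{track}) gives
$$
|g^t(\rho^j_s)-f^sg^{jh+t}x|\le K^h\ep\le r\le N^{-1/2} .
$$
For large $N$ the values of $\phi$ at these two points differ by at most
$\frac16$. Together with the definition of $\la$ this proves (\ref{approx}).
\end{proof}

\section{A subshift whose names have no short descriptions}\label{s:X}

In this section we prove Theorem \ref{main}. The subshift is built from square
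blocks. Those of each level are a random sample of the independent
concatenations of blocks of the preceding level.

\medskip

{\bf Notation.}
Let $i_0$ be the cube of a large integer. For $i\ge i_0$ put
\begin{gather*}
S_i=2\lceil i^{1/3}\log i\rceil,\qquad m_i=S_i^2,\qquad
n_{i_0}=i_0,\qquad n_{i+1}=S_in_i+1,\\
\ell_i=\lceil n_i\,i^{-1/3}\rceil,\qquad \Lambda_i=\lfloor2^{\ell_i/10}\rfloor,
\qquad c_i=\frac15-\sum_{i_0<j\le i}\frac4{\ell_j}.
\end{gather*}
We take $i_0$ so large that, for all $i\ge i_0$,
$$
n_i^{2/3}\le\ell_i\le n_i,\qquad
\tfrac12S_i\ell_i\le\ell_{i+1}\le2S_i\ell_i,\qquad c_i\ge\tfrac1{10},
$$
and so that the numerical estimates in the proof of Lemma \ref{blocks} hold.

The {\em $i$-blocks} will form a list $W_i$ of $2^{\ell_i}$ patterns of size
$n_i\times n_i$. Repetitions in the list are counted with multiplicity. We index
$W_i$ by the field with $2^{\ell_i}$ elements, and write $\av{\cdot}_i$ for the
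average over $W_i$.

For $x\in W_i^{m_i}$, let $[x]$ be the following $n_{i+1}\times n_{i+1}$
pattern. Arrange the entries of $x$ in an $S_i\times S_i$ array, and insert one
column of zeros and one row of zeros through the middle. The inserted sites make
up a proportion at most $2/n_{i+1}$ of the square. Every $(i+1)$-block will have
the form $[x]$, and so is made up of $j$-blocks and inserted zeros, for each
$j\le i$.

For a finite pattern $P$, consider the function which assigns to a square
pattern the number of occurrences of $P$ in it divided by its area. Let
$\psi_1,\psi_2,\dots$ enumerate these functions and their negatives. For a block
$w$ of level at least $j$, let
$$
\Psi_{a,j}(w)=\frac1{S_j}\sum_u\psi_a(u),
$$
where $u$ runs over the $j$-blocks from which $w$ is made.

\begin{lem}\label{blocks}
The lists $W_i$ can be chosen so that {\rm(A)} holds for $i\ge i_0$, and
{\rm(B)}, {\rm(C)} and {\rm(D)} hold for $i>i_0$.
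\begin{itemize}
\item[(A)] The average of $2^{-\ell_i\db(u,v)/2}$ over all pairs $u,v\in W_i$
is at most $2^{-c_i\ell_i}$.
\item[(B)] Let $L\in\Lcal(2n_i,\Lambda_i)$ satisfy
$\log_2|L|\le m_{i-1}\ell_{i-1}/400$. Then at most one tenth of the $i$-blocks
lie within distance $\frac1{50}$ of an $n_i\times n_i$ subpattern of a member
of $L$.
\item[(C)] For $i_0\le j<i$ and $a\le j$,
$$
\av{e^{\Psi_{a,j}}}_i\le4i^2\,\big(\av{e^{\Psi_{a,j}}}_{i-1}\big)^{m_{i-1}} .
$$
\item[(D)] The entries of a uniformly chosen $i$-block are uniformly distributed
on $W_{i-1}$ and pairwise independent.
\end{itemize}
\end{lem}

\begin{proof}
Divide the square of side $i_0$ into $\ell_{i_0}=i_0^{2/3}$ sets of equal size,
and let $W_{i_0}$ consist of the patterns which are constant on each of them.
Then (A) holds, because $(1+2^{-1/2})/2<2^{-1/5}$.

Suppose that $W=W_i$ has been chosen. We drop the index $i$, and use primes for
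the index $i+1$. Fix distinct field elements $z_1,\dots,z_m$, and put
$$
T=2^{\ell'-2\ell}\ge2^{\ell'/2}.
$$
Choose $x^1,\dots,x^T\in W^m$ uniformly and independently. Let $W'$ consist of
the $2^{\ell'}$ blocks
$$
\big[(x^\tau_k+y+y'z_k)_{k\le m}\big],\qquad 1\le\tau\le T,
$$
where $y$ and $y'$ range over the field. The blocks with a given $\tau$ form a
{\em class}. Property (D) holds within each class, and hence for $W'$. For fixed
$\tau,y,y'$ the $m$-tuple above is uniformly distributed on $W^m$, and different
classes are independent. We show that each of (A), (B) and (C) fails with
probability at most $\frac14$.

\medskip

{\em Property} (A). Since $\ell'\le n'$, for all $x,\tilde x\in W^m$ we have
$$
\ell'\,\db([x],[\tilde x])\ge\frac{\ell'}m\sum_k\db(x_k,\tilde x_k)-2 .
$$
Let $x$ and $\tilde x$ be independent and uniform. By Jensen's inequality with
exponent $\ell'/(m\ell)\le1$, and (A) for $W$,
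$$
\mathbb E\,2^{-\ell'\db([x],[\tilde x])/2}
\le2\Big(\mathbb E\,2^{-\ell\db(x_1,\tilde x_1)/2}\Big)^{\ell'/\ell}
\le2\cdot2^{-c\ell'} .
$$
Pairs from the same class form a proportion $1/T\le2^{-c\ell'}$ of all pairs. So
the average in (A) has expectation at most $3\cdot2^{-c\ell'}$. With probability
at least $\frac34$ it is at most $16\cdot2^{-c\ell'}=2^{-c'\ell'}$.

\medskip

{\em Property} (B). We begin with the usual estimate for Hamming balls under
independent concatenation, as in \cite[Section 3]{AGTW}. If a proportion $p$ of
$W$ lies in a ball of radius $\frac1{20}$, then (A) gives
$p^2\,2^{-\ell/20}\le2^{-\ell/10}$, that is, $p\le2^{-\ell/40}$. If $[x]$ is
within $\frac1{50}$ of a given pattern, then the mean distance of the entries
$x_k$ from the corresponding parts of that pattern is at most $\frac1{40}$. So at
least half of these distances are at most $\frac1{20}$. For uniform $x\in W^m$
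this has probability at most
$$
2^m\,2^{-m\ell/80}\le2^{-m\ell/100} .
$$

Fix $L$ as in (B). Call a class {\em caught} if one of its blocks is within
$\frac1{50}$ of a subpattern of a member of $L$. The classes are caught
independently, each with probability at most
$$
2^{2\ell}\,(2n')^2\,2^{m\ell/400}\,2^{-m\ell/100}\le\tfrac1{100}.
$$
By Hoeffding's inequality, the probability that more than $T/10$ classes are
caught is at most $e^{-T/100}$. By (\ref{count}), the probability that this
happens for some $L$ is at most
$$
\exp\big(4\cdot2^{\ell'/5}-2^{\ell'/2}/100\big)\le\tfrac14 .
$$

\medskip

{\em Property} (C). The function $\Psi_{a,j}$ is additive over the entries of a
block. So $\av{e^{\Psi_{a,j}}}_{i+1}$ has expectation
$(\av{e^{\Psi_{a,j}}}_i)^m$. There are at most $(i+1)^2$ pairs $(a,j)$, and we
apply Markov's inequality to each of them.
\end{proof}

Let $X$ be the set of configurations all of whose finite subpatterns occur in
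blocks. By (D), every $i$-block occurs in a block of each higher level.

Let $\nu_j$ be the law of the following stationary random configuration. Choose
a uniformly random translate of the grid of $n_j\times n_j$ squares, and fill its
squares with independent uniform $j$-blocks. Every weak limit point of $(\nu_j)$
is an invariant measure on $X$. For $i\le j$, the $i$-blocks of this
configuration have three properties which we shall use.
\begin{itemize}
\item They occupy products of intervals of length $n_i$, and in each direction
consecutive intervals are separated by at most one site.
\item They cover a set of density at least $1-\sum_{k>i}2/n_k\ge1-1/n_i$.
\item Given the translate, each of them is uniformly distributed on $W_i$. This
follows from (D).
\end{itemize}

\begin{lem}\label{growth}
$\log p_X(n)=o\big(n/(\log n)^{1/7}\big)$.
\end{lem}

\begin{proof}
Let $n_i\le n<n_{i+1}$. An $n\times n$ window in a block of high level meets at
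most four $(i+1)$-blocks, and there are at most $(4n_{i+1})^2$ possibilities for
their positions relative to the window. Given these positions, the pattern is
determined by the four blocks. It is also determined by the $i$-blocks which the
window meets, and there are at most $9(n/n_i)^2$ of those. Bounding a minimum by
a geometric mean, we get
\begin{align*}
\log_2p_X(n)&\le2\log_2(4n_{i+1})+\min\big(4\ell_{i+1},\,9(n/n_i)^2\ell_i\big)\\
&\le2\log_2(4n_{i+1})+6n\,\frac{\ell_i}{n_i}\sqrt{2S_i}
=O\big(n\,i^{-1/6}\sqrt{\log i}\,\big).
\end{align*}
It remains to note that $\log n\le\log n_{i+1}=O(i\log i)$.
\end{proof}

\begin{lem}\label{ue}
The subshift $X$ is minimal and uniquely ergodic. Its invariant measure is
$\nu=\lim\nu_j$.
\end{lem}

\begin{proof}
Fix $\psi=\psi_a$ and $j\ge\max(a,i_0)$. For $i\ge j$ put
$t_i=m_j\cdots m_{i-1}/S_j$. For $w\in W_i$, the number $\Psi_{a,j}(w)/t_i$ is
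the mean of $\psi$ over the $j$-blocks of $w$. It differs from $\psi(w)$ by
$O(1/n_j)$, uniformly in $i$ and $w$. Iterating (C), we obtain
$$
\frac1{t_i}\log\av{e^{\Psi_{a,j}}}_i
\le S_j\log\av{e^{\psi/S_j}}_j+\sum_{k>j}\frac{\log(4k^2)}{t_k}
\le\av{\psi}_j+O\Big(\frac{\log j}{S_j}\Big).
$$
Every $w\in W_i$ satisfies
$\Psi_{a,j}(w)\le\ell_i+\log\av{e^{\Psi_{a,j}}}_i$. Also $\ell_i/t_i\to0$ as
$i\to\infty$, because $t_i$ is of order $n_i^2$ for fixed $j$. Letting first $i$
and then $j$ tend to infinity, we get
$$
\limsup_{i\to\infty}\ \max_{W_i}\psi\le\liminf_{j\to\infty}\av{\psi}_j .
$$
The same holds for $-\psi$. So the frequency of each finite pattern in an
$i$-block converges as $i\to\infty$, uniformly over $W_i$.

Every sufficiently large square pattern of $X$ is covered by whole $i$-blocks, up
to a proportion $O(1/n_i)$ of its sites. Hence pattern frequencies exist
uniformly on $X$, and $X$ is uniquely ergodic. In particular $\nu_j\to\nu$. A
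pattern which occurs in an $i$-block has $\nu_j$-measure at least
$2^{-\ell_i}/(2n_i^2)$ for all $j\ge i$. Thus $\nu$ has full support, and $X$ is
minimal.
\end{proof}

The inserted zeros act like the spacer in Chacon's transformation.

\begin{lem}\label{wm}
The action $\Xb$ is weakly mixing.
\end{lem}

\begin{proof}
Let $F$ be an eigenfunction, with $|F|=1$ and $F\circ\sig^v=\gamma(v)F$. We must
show that the character $\gamma$ is trivial. Given $\ep>0$, choose $F'$ depending
on finitely many coordinates, with $|F'|\le1$ and $\|F-F'\|_1<\ep$. For
$w\in W_i$ put
$$
\Phi(w)=n_i^{-2}\sum_v\overline{\gamma(v)}\,F'(\sig^vw),
$$
summing over those $v\in[0,n_i)^2$ for which $w$ determines the value of $F'$.

For fixed $i$, take a weak limit point of the joint laws, under $\nu_j$, of the
configuration $x$ and the set of lower left corners of its $i$-blocks. It is
stationary and projects to $\nu$. The event that the origin is a corner has
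probability at least $(1-1/n_i)n_i^{-2}$, and its translates by $[0,n_i)^2$ are
disjoint. Given this event, the block $w$ at the origin is uniform on $W_i$, and
$$
|\Phi(w)-F(x)|\le n_i^{-2}\sum_{v\in[0,n_i)^2}|F-F'|(\sig^vx)+O(1/n_i).
$$
Integrating, we find that $\av{|\Phi|}_i\ge1-\ep-o(1)$ as $i\to\infty$.

If $w\in W_{i+1}$ has entries $w_k$ at the positions $v_k$, then
$$
\Phi(w)=\frac1{m_i}\sum_k\overline{\gamma(v_k)}\,\Phi(w_k)+o(1).
$$
By the pairwise independence in (D),
$$
\av{|\Phi|^2}_{i+1}\le\Big|\frac1{m_i}\sum_k\gamma(v_k)\Big|^2+\frac1{m_i}+o(1).
$$
Since $\ep$ was arbitrary, $|m_i^{-1}\sum_k\gamma(v_k)|\to1$.

This mean is the product of a horizontal and a vertical factor. With
$z=\gamma(n_i,0)$ and $H=S_i/2$, the horizontal factor is
$$
\Big(\frac1H\sum_{k=0}^{H-1}z^k\Big)\cdot\frac{1+z^H\gamma(1,0)}2 .
$$
Both terms must tend to $1$ in modulus. Write $z=e^{\sqrt{-1}\,\theta}$ with
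$|\theta|\le\pi$. The first term has modulus
$|\sin(H\theta/2)/(H\sin(\theta/2))|$, so $H\theta\to0$ and $z^H\to1$. The second
term now gives $\gamma(1,0)=1$. In the same way $\gamma(0,1)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Lemmas \ref{growth}, \ref{ue} and \ref{wm}, it remains to prove (3)
and freeness.

Suppose that $\pi$ is a factor map from a regular system $(M,\mu,f,g)$ onto
$\Xb$. Let $\chi(x)$ be the symbol of $\pi(x)$ at the origin, so that
$\pi(x)(s,t)=\chi(f^sg^tx)$ almost surely. Choose a Lipschitz function
$\phi:M\to[0,1]$ with $\int|\phi-\chi|\,d\mu\le\frac1{2400}$.

By Lemma \ref{good}, $\sum_i\Delta_{2n_i}<\infty$. So there are arbitrarily large
$i$ with $\Delta_{2n_i}\le1/i$. For such an $i$, apply Theorem \ref{desc} with
$N=2n_i$ and $\Lambda=\Lambda_i$. Here $\del$ is of order $i^{-1/3}$, so it lies
in $[N^{-1/2},1]$ and $\Delta_N/\del^3$ is bounded. We obtain
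$L\in\Lcal(2n_i,\Lambda_i)$ with $\log|L|\le C'n_i$, where $C'$ does not depend
on $i$. On the other hand, $m_{i-1}\ell_{i-1}$ is of order $n_i\log i$. So if $i$
is large enough, (B) applies to $L$.

Let $U$ be the clopen set of configurations whose restriction to $[0,N)^2$ is
within $\frac1{200}$ of a member of $L$. We estimate $\nu(U)$ in two ways.

By Markov's inequality, for $x$ in a set of measure at least $\frac34$ the mean
of $|\phi-\chi|(f^sg^tx)$ over $[0,N)^2$ is at most $\frac1{600}$. If $u$
satisfies (\ref{approx}), then $|\phi-\chi|(f^sg^tx)\ge\frac13$ at every site
where $u$ differs from $\pi(x)$. Thus $\pi(x)\in U$ whenever $x$ belongs both to
this set and to the set provided by Theorem \ref{desc}. Hence
$$
\nu(U)\ge\tfrac14 .
$$

Now consider $\nu_j$ with $j\ge i$, and condition on the translate of the grid.
The square $[0,N)^2$ contains a whole $i$-block, which occupies a quarter of it
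and is uniform on $W_i$. If the configuration is in $U$, this block is within
$\frac1{50}$ of a subpattern of a member of $L$. By (B),
$\nu_j(U)\le\frac1{10}$, and therefore
$$
\nu(U)\le\tfrac1{10}.
$$
This contradiction proves (3).

If $\Xb$ were not free, then by ergodicity and full support some $\sig^v$ with
$v\ne0$ would be the identity on $X$. Then $X$ would be a subshift over
$\Z^2/\Z v\cong\Z\times\Z/l\Z$, for some $l\ge1$. The map
$$
x\mapsto\Big(\sum_{n\ge0}x(n,a)3^{-n},\ \sum_{n<0}x(n,a)3^{n}\Big)_{a\in\Z/l\Z}
$$
embeds such a subshift in $\R^{2l}$. In these coordinates every shift is affine
on each piece of a finite clopen partition. So $\Xb$ would itself be isomorphic
to a regular system, contrary to (3).
\end{proof}

\begin{rmk}
Theorem \ref{main} has a topological consequence. No compact invariant set of a
$C^{1+\al}$ action of $\Z^2$ on a compact manifold is conjugate to $X$, or even
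has $X$ as a topological factor. Indeed, an invariant measure on such a set would
project to $\nu$. By contrast, every subshift over $\Z$ embeds in a horseshoe.
\end{rmk}

\section{Slow entropy does not detect smooth models}\label{s:slow}

For a $\Z^2$ action $\Yb$ and a finite partition $\xi$, let
$\Cov_{\Yb}(\xi,n,\ep)$ be the least number of closed $\db$-balls of radius
$\ep$ which cover the $\xi$-names on $[0,n)^2$ of a set of measure at least
$1-\ep$. The upper and lower slow entropies of \cite{KT} are obtained by
comparing these numbers with a chosen scale as $n\to\infty$, and then taking the
supremum over $\ep$ and $\xi$.

\begin{defn}
Write $\Yb\preceq\Yb'$ if for all $\xi$ and $\ep$ there are $\xi'$ and $\ep'$
such that $\Cov_{\Yb}(\xi,n,\ep)\le\Cov_{\Yb'}(\xi',n,\ep')$ for all large $n$.
The two actions have {\em the same growth} if $\Yb\preceq\Yb'$ and
$\Yb'\preceq\Yb$.
\end{defn}

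Actions with the same growth have the same upper and lower slow entropy along
squares, with respect to every scale.

\begin{thm}\label{same}
There are two free ergodic $\Z^2$ actions with the same growth, all of whose
elements have zero entropy, such that the first is isomorphic to an action by
automorphisms of $\T^4$ with an invariant Borel measure, while the second has no
smooth model.
\end{thm}

\begin{proof}
We use a family of one dimensional processes of a kind familiar from the theory
of scaling entropy \cite{Za}. Fix an integer $a\ge8$. Let $U_0=\{0,1\}$. Let
$U_{k+1}=\{uu:u\in U_k\}$ if $k$ is a power of $2^a$, and let
$U_{k+1}=\{uu':u,u'\in U_k\}$ otherwise. Then $(U_k,\db)$ is isometric to a
Hamming cube, whose dimension $e_k$ is of order $2^kk^{-1/a}$.

Let $Y_a$ be a weak limit point, as $k\to\infty$, of the processes obtained by
concatenating independent uniform words of $U_k$ with a uniform phase. Consider
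the mean of a fixed function over the $U_j$-subwords of a uniform word in $U_k$.
Its variance is unchanged by a step of the first kind, and is halved by a step of
the second kind. It follows that $Y_a$ is ergodic.

Let $2^{k+1}\le n<2^{k+2}$. The process $Y_a$ has at most $2^{k+2}4^{e_{k+2}}$
words of length $n$. On the other hand, a window of length $n$ contains a
uniform word of $U_k$, which occupies at least a quarter of it. So a set of words
of length $n$ with diameter at most $\frac1{50}$ has measure at most
$ne^{-ce_k}$, for an absolute constant $c>0$. Thus the logarithm of the number of
words, and the logarithm of the covering number for $\ep=\frac1{100}$, are both
of order
$$
h_a(n)=n/(\log n)^{1/a}.
$$

Let $Y$ be an ergodic joining of $Y_8,Y_9,\dots$. It is aperiodic and has zero
entropy. Let $\Yb$ be the $\Z^2$ action on $Y\times\T$ in which the first
generator acts on $Y$, and the second acts on $\T$ by an irrational rotation.
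This action is free and ergodic. Applying the theorem of Lind and Thouvenot to
each of the two coordinates, we obtain a model of $\Yb$ by automorphisms of
$\T^2\times\T^2$.

The second action is $\Xb\times\Yb$. It is free, and it is ergodic because $\Xb$
is weakly mixing. It has $\Xb$ as a factor, so it has no smooth model by Theorem
\ref{main}. All elements of both actions have zero entropy, and clearly
$\Yb\preceq\Xb\times\Yb$.

Conversely, let $\xi$ be a finite partition for $\Xb\times\Yb$, and let $\ep>0$.
After a change on a set of measure less than $\ep^2$, it becomes a partition
$\hat\xi$ which depends only on finitely many coordinates of $X,Y_8,\dots,Y_a$,
for some $a$, and on a partition of $\T$ into intervals. By Markov's inequality,
$\Cov_{\Xb\times\Yb}(\xi,n,\ep)$ is at most the number of $\hat\xi$-names on
$[0,n)^2$. By Lemma \ref{growth} and the count above, this number is
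$\exp O(h_a(n))$. Since $h_a=o(h_{a+1})$, for large $n$ it is smaller than
$\Cov_{\Yb}(\xi',n,\frac1{100})$, where $\xi'$ is the partition by the zeroth
coordinate of $Y_{a+1}$. Hence $\Xb\times\Yb\preceq\Yb$.
\end{proof}

\section{The theorem for $\Z^k$ actions}\label{s:Zk}

The passage to higher rank requires only a product.

\begin{thm}
For every $k\ge2$ there is a minimal, uniquely ergodic $\Z^k$ subshift, with
$\exp o(n/(\log n)^{1/7})$ patterns on the cube of side $n$, whose measure
preserving action is free and weakly mixing and is not a factor of any action
with a smooth model.
\end{thm}

\begin{proof}
Let $Z$ be Chacon's subshift, which is minimal, uniquely ergodic and weakly
mixing, and has linear word complexity. Let the first two generators of $\Z^k$
act on $X$, and let each of the others act on its own copy of $Z$. This makes
$X\times Z^{k-2}$ a minimal $\Z^k$ subshift with $O(n^{k-2}p_X(n))$ patterns of
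side $n$. Its only invariant measure is the product measure, for which the action
is free and weakly mixing. If it were a factor of a $C^{1+\al}$ action, then the
first two generators of that action would form a regular system with $\Xb$ as a
factor. This contradicts Theorem \ref{main}.
\end{proof}

Lemma \ref{pin} uses the H\"older continuity of the derivative, and our results
make no assertion about models which are only $C^1$. Nor do we claim that the
growth rate in Theorem \ref{main} is the smallest possible.

\begin{prob}
For which sublinear functions $h$ does every free ergodic $\Z^2$ subshift with
$\log p_X(n)\le h(n)$ have a $C^{1+\al}$ model?
\end{prob}

\end{document}
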